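\documentclass[10pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\II}{\mathbf{I}_1}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Fl}{Fl}

\begin{document}

\begin{frontmatter}
\title{Sharp Riesz potential estimates for minimizers of functionals with $(p,q)$-growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

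\begin{abstract}
We bound the gradient of minimizers of functionals with $(p,q)$-growth pointwise by the linear Riesz potential of the source term. For $N\geq 3$, the bound controls $|\nabla U|^{\theta}$ for every $0<\theta<p-1-\frac{(N-2)(q-p)}{2}$, and it fails for every larger exponent. Consequently, a bounded Riesz potential implies Lipschitz regularity when $q<p+\frac{2(p-1)}{N-2}$, and does not when $q>p+\frac{2(p-1)}{N-2}$, even for bounded minimizers. This extends the linear potential theory of Kuusi and Mingione to nonuniformly elliptic problems, for all $p>1$.
\end{abstract}
\end{frontmatter}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\Om\subset\RR^N$, $N\geq2$, be open, let $1<p\leq q<\infty$, and let $\mu\in W^{-1,p'}_{\loc}(\Om)$ be a signed Radon measure. We study local minimizers of $\int F(\nabla U)\,dx-\int U\,d\mu$. These are the functions $U\in W^{1,p}_{\loc}(\Om)$ with $F(\nabla U)\in L^1_{\loc}(\Om)$ such that
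\begin{equation}\label{mainprob}
\int_B F(\nabla U)\,dx\leq\int_B F(\nabla U+\nabla\varphi)\,dx-\langle\mu,\varphi\rangle
\end{equation}
for all balls $B\Subset\Om$ and all $\varphi\in W^{1,p}_0(B)$. The integrand $F\in C^1(\RR^N)\cap C^2(\RR^N\setminus\{0\})$ is normalized by $F(0)=0$ and $DF(0)=0$. We assume that, for some $m,M>0$ and $\lambda\in[0,1]$, and for all $z\neq0$ and $\xi\in\RR^N$,
\begin{equation}\label{hyp}
m|z|_\lambda^{p-2}|\xi|^2\leq D^2F(z)\xi\cdot\xi\leq M\left(|z|_\lambda^{p-2}+|z|_\lambda^{q-2}\right)|\xi|^2,\qquad |z|_\lambda:=(\lambda^2+|z|^2)^{1/2}.
\end{equation}

\begin{definition}
The Riesz potential of $|\mu|$ over a set $E$ is
\[
\II^{\mu}(x,E):=\int_E\frac{d|\mu|(y)}{|x-y|^{N-1}}.
\]
We write $\II^f$ when $d\mu=f\,dx$, and we omit $E$ when $E=\RR^N$.
\end{definition}

Our main result is the following pointwise estimate.

\begin{theorem}\label{maintheorem}
Let $F$ satisfy \eqref{hyp}, and let $\beta$ be such that
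\begin{equation}\label{restriction}
\beta>\tfrac12\max\{N-2,1\}\qquad\text{and}\qquad\theta:=p-1-\beta(q-p)>0.
\end{equation}
If $U$ is a local minimizer and $B$ is a ball with $2B\Subset\Om$, then
\begin{equation}\label{mainest}
|\nabla U(x)|^{\theta}\leq C\,\II^\mu(x,2B)+C\left(1+\fint_B F(\nabla U)\,dy\right)^{\frac{q-1}{p}}\qquad\text{for a.e. }x\in\tfrac12B,
\end{equation}
where $C$ depends only on $N,p,q,m,M$ and $\beta$.
\end{theorem}

Functions in the Lorentz space $L(N,1)$ belong to $W^{-1,p'}_{\loc}$ and have locally bounded Riesz potential. Hence we obtain a Lipschitz criterion.

\begin{corollary}\label{cor}
Let $q<p+\frac{2(p-1)}{\max\{N-2,1\}}$. If $\II^\mu(\cdot,B)$ is bounded for every ball $B\Subset\Om$, then every local minimizer is locally Lipschitz. This applies in particular when $d\mu=f\,dx$ with $f\in L(N,1)(\Om)$.
\end{corollary}

For $N\geq3$, both the exponent and the range are optimal, up to the endpoint.

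\begin{theorem}\label{sharp}
Let $N\geq3$, $1<p\leq q<\infty$, $\lambda\in[0,1]$ and $\Om=\RR^N$, and set
\[
\theta_*:=p-1-\frac{(N-2)(q-p)}{2}.
\]
There is an integrand $F$, satisfying \eqref{hyp} for some $m,M>0$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $\theta>\max\{\theta_*,0\}$, then there is no constant $C$ for which \eqref{mainest} holds for all smooth minimizers with smooth data.
\item If $q>p+\frac{2(p-1)}{N-2}$, then there are a compactly supported $f\in L^1$ with $\sup_{\RR^N}\II^f<\infty$ and a corresponding local minimizer $U$ which lies in $W^{1,s}_{\loc}$ for every $s<\infty$, but is not Lipschitz near the origin.
\end{enumerate}
\end{theorem}

\subsection{Comparison to Previous Results}

The gradient theory for $(p,q)$-growth goes back to Marcellini \cite{Mar89,Mar91}, and examples \cite{Gia,Mar91} show that $q$ cannot be too far from $p$. For $\mu=0$, Bella and Sch\"affner \cite{BS20} proved Lipschitz regularity when $\frac qp<1+\frac2{N-1}$, and Sch\"affner \cite{Sch} treated $q<3p$ in the plane.

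Beck and Mingione \cite{BM} brought nonlinear potentials into this theory. For $N\geq3$ they showed that $f\in L(N,1)$ gives Lipschitz minimizers if $\frac qp<1+\min\{\frac2N,\frac{4(p-1)}{p(N-2)}\}$. This range was enlarged in \cite{BS24} to
\begin{equation}\label{BSrange}
q<p+\min\left\{\frac{2p}{N-1},\frac{4(p-1)}{N-3}\right\}.
\end{equation}
Adimurthi and Tewary \cite{AT}, whose work is our starting point, obtained the same conclusion for bounded minimizers when $q<p+1+p\min\{\frac1N,\frac{2(p-1)}{Np+2-2p}\}$. The estimates in this line of work are not pointwise. They bound the supremum of $|\nabla U|$ through the supremum of the potential
\[
\mathbf P_1^f(x,R)=\int_0^R\Big(\fint_{B_\rho(x)}|f|^2\,dy\Big)^{1/2}d\rho .
\]
This potential dominates the Riesz potential, requires $f\in L^2_{\loc}$, and is not defined for measures.

Much more is known when $p=q$. The pointwise bound of $|\nabla U|^{p-1}$ by the Riesz potential is due to Mingione \cite{Min} for $p=2$, to Duzaar and Mingione \cite{DM} for $2-\frac1N<p<2$, and to Kuusi and Mingione \cite{KM} for $p>2$. See Dong and Zhu \cite{DZ} for smaller $p$, and Baroni \cite{Bar} for uniformly elliptic equations with Orlicz growth. For $p\neq2$, these proofs rely on the $C^{1,\sigma}$ decay of solutions of the homogeneous equation. This tool is too weak under \eqref{hyp}. Where the gradient has size $L$, the ellipticity ratio is of order $K=L^{q-p}$, and for $N\geq3$ the H\"older exponent supplied by the De Giorgi--Nash--Moser theory is exponentially small in terms of $K$ (see \cite{Gue} and the references there).

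We record some observations on the results.
\begin{enumerate}[label=(\roman*)]
\item To our knowledge, \eqref{mainest} is the first pointwise Riesz potential estimate under the general condition \eqref{hyp} with $p<q$. For $p=q$ it has the classical exponent $\theta=p-1$. The constant does not involve the $W^{-1,p'}$ norm of $\mu$.
\item Let $N\geq3$ and $p<N-1$. Then the range \eqref{BSrange} contains exponents $q>p+\frac{2(p-1)}{N-2}$. For these, the $L(N,1)$ criterion holds and, by Theorem \ref{sharp}, the Riesz potential criterion fails. The two criteria therefore have different ranges of validity.
\item If $N\geq3$ and $p>N-1$, then Corollary \ref{cor} enlarges the range \eqref{BSrange} for data in $L(N,1)$.
\item If $N=2$ and $q<3p-2$, then Corollary \ref{cor} covers the borderline space $L(2,1)$. In the plane, \cite{BM} requires a stronger condition of the form $L^2(\log L)^a$.
\item Boundedness of the minimizer, which is the source of the improvement in \cite{AT}, does not change the threshold for the Riesz potential criterion. Indeed, the minimizer in Theorem \ref{sharp}(b) is H\"older continuous with every exponent below one.
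\item We do not decide the endpoint $\beta=\frac{N-2}2$ for $p<q$, and we do not claim that the range is optimal for $N=2$.
\end{enumerate}

We now outline the proof. We switch on the source term one dyadic annulus at a time, starting far from $x$. Two consecutive solutions solve the homogeneous equation near $x$, and the flux between them through any level set of their difference is at most the mass that has been added. The main point (Proposition \ref{stability}) is that such a flux $\ve$ raises the $\theta$-th power of the Lipschitz constant by at most $C\ve$ at unit scale. These increments add up to the Riesz potential, and no quantitative decay of oscillation is needed.

Sections \ref{sec:prelim} and \ref{sec:reg} contain the preliminaries and the regularization, and Section \ref{sec:cacc} contains two Caccioppoli inequalities. In Section \ref{sec:improve} we show that the set where the gradient is almost maximal is small. For $p>2$ the degeneracy prevents a linear bound for the difference of the two solutions, and we replace it by an induction on the width of a truncation. The De Giorgi iteration is carried out in Section \ref{sec:dg}, the potential estimate is derived in Section \ref{sec:pot}, and we pass to the limit in Section \ref{sec:limit}. Theorem \ref{sharp} is proved in Section \ref{sec:sharp}.

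Several tools are borrowed. The radial cut-off combined with the Sobolev inequality on spheres is due to Bella and Sch\"affner \cite{BS20,BS24}. Testing with truncations follows Boccardo and Gallou\"et \cite{BG}. The idea of summing increments of levels over dyadic scales comes from Kilpel\"ainen and Mal\'y \cite{KMa}, and was applied to gradients in \cite{Min,BM}. The last step of Section \ref{sec:improve} plays the role of the integration by parts in \cite{AT}.

\section{Notations and Preliminaries}\label{sec:prelim}

\subsection{Notations}
\begin{itemize}
\item We write $a\lesssim b$ for $a\leq Cb$, where $C$ depends only on $N,p,q,m,M,\beta$. Balls are centered at the origin unless a center is displayed.
\item By a \emph{solution} we mean a weak solution of $\dv DF(\nabla u)=0$ of class $C^1$.
\item For a bounded closed interval $I$, we denote by $\pi_I:\RR\to I$ the nearest point projection.
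\item We set $\cD(z,z'):=(DF(z)-DF(z'))\cdot(z-z')\geq0$.
\item Given $\beta$ as in \eqref{restriction}, we fix $\alpha>\max\{\frac{N-3}2,0\}$ and $\gamma\in(0,1)$ such that $\beta=\alpha+\frac12+3\gamma$, and we put
\[
\kappa:=1+\frac1\alpha,\qquad\omega:=\frac\gamma\kappa,\qquad b:=2^{4+\kappa}.
\]
Note that $\alpha\kappa=\alpha+1$, and that $\kappa<\frac{N-1}{N-3}$ if $N\geq4$.
\end{itemize}

\begin{definition}\label{defflux}
The \emph{flux} between two functions $u$ and $v$ in a ball $B$ is
\[
\Fl(u,v;B):=\sup_I\frac1{|I|}\int_{B\cap\{u-v\in I\}}\cD(\nabla u,\nabla v)\,dx,
\]
where $I$ runs over all bounded intervals of positive length.
\end{definition}

\subsection{Preliminaries for Regularization}
Integrating \eqref{hyp} gives the standard bounds
\begin{equation}\label{basic}
|z|^p\lesssim1+F(z),\qquad F(z)\lesssim1+|z|^q,\qquad(\lambda+|z|+|z'|)^{p-2}|z-z'|^2\lesssim\cD(z,z').
\end{equation}
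By convexity, $DF(z)\cdot\xi\leq F(\xi)+DF(z)\cdot z$ for all $\xi$. Optimizing in $\xi$, we get
\begin{equation}\label{dual}
|DF(z)|^{q'}\lesssim1+DF(z)\cdot z.
\end{equation}

We call $F$ \emph{regular} if, in addition to \eqref{hyp}, $D^2F(z)\geq c_F(|z|_\lambda^{p-2}+|z|_\lambda^{q-2})\,\mathrm{Id}$ for some $c_F>0$. A regular integrand is uniformly elliptic. The direct method, the usual $L^\infty$ bound and Lieberman's theorem \cite[Theorem 1.7]{Lie} then give the following result, which we only use qualitatively.

\begin{theorem}\label{lieb}
Let $F$ be regular, let $B$ be a ball, and let $g\in C^\infty(\overline B)$ and $f\in L^\infty(B)$. There is a unique minimizer $u$ of $\int_B(F(\nabla u)-fu)\,dx$ in $g+W_0^{1,q}(B)$. It satisfies
\begin{equation}\label{EL}
\int_B DF(\nabla u)\cdot\nabla\varphi\,dx=\int_Bf\varphi\,dx\qquad\text{for all }\varphi\in W_0^{1,q}(B).
\end{equation}
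Moreover, $u\in L^\infty(B)\cap C^{1,\sigma}_{\loc}(B)$ for some $\sigma>0$, with bounds that depend on $f$ only through $\|f\|_{L^\infty}$.
\end{theorem}

\subsection{Preliminaries on spheres}
For a nonnegative $g\in L^1(B_1)$ and a measurable set $E\subset B_1$, define
\[
[g]:=\int_{1/4}^1\left(\int_{\partial B_\rho}g\,d\mathcal H^{N-1}\right)^{1/\kappa}d\rho,\qquad[E]:=[\one_E].
\]
This quantity is monotone and countably subadditive, and H\"older's inequality gives $[E]\leq|E|^{1/\kappa}$. The next lemma is a form of the argument in \cite{BS20,BS24}.

\begin{lemma}\label{sphere}
\begin{enumerate}[label=(\alph*)]
\item If $\psi\in W^{1,2}(B_1)$ and $a>0$, then $[\{|\psi|\geq a\}]\lesssim a^{-2}\|\psi\|_{W^{1,2}(B_1)}^2$.
\item Let $\frac14\leq r'<r<1$ and $g\geq0$. There is a Lipschitz function $0\leq\eta\leq1$, equal to $1$ in $B_{r'}$ and to $0$ outside $B_r$, such that
\[
\int g|\nabla\eta|^2\,dx\lesssim(r-r')^{-1-\kappa}[g\one_{B_r}]^\kappa.
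\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), use the embedding $W^{1,2}(\partial B_\rho)\subset L^{2\kappa}(\partial B_\rho)$ and integrate in $\rho$. For (b), let $G$ be the set of $\rho\in(r',r)$ such that $(\int_{\partial B_\rho}g)^{1/\kappa}\leq2[g\one_{B_r}]/(r-r')$. Then $|G|\geq(r-r')/2$, and we take $\eta(x)=|G\cap(|x|,r)|/|G|$.
\end{proof}

\subsection{An iteration lemma}

\begin{lemma}\label{iter}
For every $C_0\geq1$ there is $\xi_0=\xi_0(C_0,\alpha)>0$ with the following property. If $0<\xi\leq\xi_0$ and the numbers $X_j\geq0$ satisfy
\[
X_0\leq\xi,\qquad X_{j+1}\leq C_0b^j\left(X_j^\kappa+\xi\,b^{-(1+\alpha)j}\right),
\]
then $X_j\to0$.
\end{lemma}

\begin{proof}
Choose $\xi_0\leq1$ so that $C_0(\xi^{\kappa/2}+\xi)\leq\xi^{1/2}b^{-\alpha}$ for all $\xi\leq\xi_0$. Since $\alpha\kappa=1+\alpha$, induction gives $X_j\leq\xi^{1/2}b^{-\alpha j}$.
\end{proof}

\section{Regularization}\label{sec:reg}

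\subsection{Approximation Scheme}\label{scheme}
Let $U$ and $B$ be as in Theorem \ref{maintheorem}. Let $\varrho_n$ be standard mollifiers whose radii are smaller than that of $B$ and tend to zero. Set $U_n:=U*\varrho_n$, $f_n:=\mu*\varrho_n$ and
\[
F_n(z):=F(z)+\delta_n(|z|_\lambda^q-\lambda^q),\qquad\delta_n:=\frac1n\left(1+\int_B|\nabla U_n|_\lambda^q\,dx\right)^{-1}.
\]
Each $F_n$ is regular and satisfies \eqref{hyp} with constants independent of $n$. By Jensen's inequality,
\begin{equation}\label{jensen}
\limsup_{n\to\infty}\int_BF_n(\nabla U_n)\,dx\leq\int_BF(\nabla U)\,dx.
\end{equation}
We denote by $u^{(n)}$ the minimizer given by Theorem \ref{lieb} for the data $F_n$, $U_n$ and $f_n$.

\subsection{Flux between two minimizers}

\begin{lemma}\label{fluxlemma}
Let $F$ be regular, and let $u,v\in g+W^{1,q}_0(B)$ satisfy \eqref{EL} with right-hand sides $f$ and $\tilde f$. Then $\Fl(u,v;B)\leq\|f-\tilde f\|_{L^1(B)}$.
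\end{lemma}

\begin{proof}
Test the difference of the equations with $\pi_I(u-v)-\pi_I(0)$, which lies in $W_0^{1,q}(B)$ and is bounded by $|I|$.
\end{proof}

\section{Caccioppoli Inequalities}\label{sec:cacc}

In Sections \ref{sec:cacc}--\ref{sec:dg} we work in the following normalized setting. In place of \eqref{hyp}, we assume that
\begin{equation}\label{norm1}
m|z|_\lambda^{p-2}\,\mathrm{Id}\leq D^2F(z)\leq K|z|_\lambda^{p-2}\,\mathrm{Id}\qquad\text{for }0<|z|\leq1.
\end{equation}
We are given $\Delta\in(0,\frac12]$ and two solutions $u,v$ in $B_1$ such that
\begin{equation}\label{norm2}
|\nabla u|\leq1,\qquad|\nabla v|\leq k:=1-\Delta,\qquad\Fl(u,v;B_1)\leq\ve:=K^{-\beta}\Delta.
\end{equation}
The implicit constants are independent of $K$ and $\Delta$. We assume that $K\geq K_0$, where $K_0=K_0(N,p,m,\beta)$ is large and will be increased finitely many times. We write
\[
w:=u-v,\qquad d:=\cD(\nabla u,\nabla v),\qquad h_0:=K^{-\frac12-\gamma},\qquad T:=\Delta h_0,\qquad y:=K^{-\alpha-2\omega}.
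\]
We may assume $h_0<\frac1{16}$. The choice of the exponents gives
\begin{equation}\label{numbers}
\frac\ve T\leq y,\qquad\frac{\ve T}{\Delta^2}=\frac{\ve h_0^2}{T}\leq y^\kappa,\qquad Ky^\kappa\leq y.
\end{equation}
For $|z|,|z'|\leq1$, condition \eqref{norm1} implies
\begin{align}
|z-z'|^2&\lesssim\cD(z,z')&&\text{if }p\leq2\text{ or }\max\{|z|,|z'|\}\geq\tfrac18,\label{lower}\\
|DF(z)-DF(z')|^2&\lesssim K\cD(z,z')&&\text{if }p>2.\label{upper}
\end{align}
The second bound holds because $\int_0^1D^2F(z'+t(z-z'))\,dt$ is symmetric with eigenvalues in $[0,CK]$.

\begin{lemma}\label{cacc1}
Let $l\geq\frac12$ and $\psi:=(\partial_1u-l)_+$. Then $\psi\in W^{1,2}_{\loc}(B_1)$, and every Lipschitz $\eta$ with compact support in $B_1$ satisfies
\[
\int|\nabla(\eta\psi)|^2\,dx\lesssim K\int\psi^2|\nabla\eta|^2\,dx.
\]
\end{lemma}

\begin{proof}
In the open set $\{\partial_1u>\frac14\}$, the matrix $D^2F(\nabla u)$ is symmetric with eigenvalues in $[C^{-1},CK]$. Difference quotients show that $u\in W^{2,2}_{\loc}$ in this set, and that $\dv(D^2F(\nabla u)\nabla\partial_1u)=0$ there. Test with $\eta^2\psi$ and use the Cauchy--Schwarz inequality for this matrix.
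\end{proof}

The second inequality concerns finite differences of approximate solutions. Let $g$ be Lipschitz in $B_1$ with $|\nabla g|\leq1$. For $|x|\leq\frac78$ and $0\leq h\leq h_0$, set
\[
W_h[g](x):=g(x+he_1)-g(x)-kh,\qquad W[g]:=\max_{0\leq h\leq h_0}W_h[g].
\]
Since $W_0[g]=0$ and $\partial_hW_h[g]\leq\Delta$, we have $0\leq W[g]\leq T$. For a level $l\in(0,T)$, define
\[
\Phi(x):=\left(\fint_0^{h_0}(W_h[g](x)-l)_+^2\,dh\right)^{1/2},\qquad
\cE(x):=\fint_0^{h_0}\cD\big(\nabla g(x+he_1),\nabla g(x)\big)\one_{\{W_h[g](x)>l\}}\,dh.
\]
The function $\Phi$ is Lipschitz, and $\Phi\leq T\one_{\{W[g]>l\}}$. Averaging in $h$ is what removes the degeneracy of the equation.

\begin{lemma}\label{cacc2}
Let $p>2$, and suppose that for some $a\geq0$,
\begin{equation}\label{approx}
\left|\int DF(\nabla g)\cdot\nabla\varphi\,dx\right|\leq a\|\varphi\|_{L^\infty}
\end{equation}
for all Lipschitz $\varphi$ with compact support in $B_1$. Then the following hold.
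\begin{enumerate}[label=(\alph*)]
\item If $\tau>0$, then $\Phi^2\geq\tau^3T^2/3$ on $\{W[g]>l+\tau T\}$.
\item $|\nabla\Phi|^2\lesssim\cE$ a.e., and $\Phi^2\lesssim T^2\cE$ a.e. on $\{|\nabla g|<\frac18\}$.
\item For every Lipschitz $0\leq\eta\leq1$ that vanishes outside $B_{7/8}$,
\[
\int\eta^2\cE\,dx+\int|\nabla(\eta\Phi)|^2\,dx\lesssim aT+K\int\Phi^2|\nabla\eta|^2\,dx.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We write $W_h=W_h[g]$.

(a) Suppose that $W_{h_*}(x)>l+\tau T$. Then $h_*\geq\tau h_0$, and $W_h(x)-l\geq\tau T-\Delta(h_*-h)$ for $h\in[h_*-\tau h_0,h_*]$. Square and integrate in $h$.

(b) Let $H:=\{h\in(0,h_0):W_h(x)>l\}$. By the Cauchy--Schwarz inequality,
\[
|\nabla\Phi(x)|^2\leq\frac1{h_0}\int_H|\nabla g(x+he_1)-\nabla g(x)|^2\,dh.
\]
If $|\nabla g(x)|\geq\frac18$, we conclude by \eqref{lower}. Suppose now that $|\nabla g(x)|<\frac18$. We have
\[
\int_H(\partial_1g(x+he_1)-k)\,dh=(W_{h_0}(x)-l)_+\geq0.
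\]
Since $k\geq\frac12$ and $\partial_1g\leq1$, it follows that $\partial_1g(x+he_1)\geq\frac14$ on at least a third of $H$. By \eqref{lower}, $|H|/h_0\lesssim\cE(x)$. Both claims follow, because $|\nabla\Phi(x)|^2\leq4|H|/h_0$ and $\Phi(x)^2\leq T^2|H|/h_0$.

(c) Apply \eqref{approx} to $\varphi=\eta^2(W_h-l)_+$ and to $\varphi(\cdot-he_1)$, and subtract. With $\cD_h(x):=\cD(\nabla g(x+he_1),\nabla g(x))$, the bound \eqref{upper} gives
\[
\int_{\{W_h>l\}}\eta^2\cD_h\,dx\leq2aT+C\int\eta\,(W_h-l)_+(K\cD_h)^{1/2}|\nabla\eta|\,dx.
\]
Use Young's inequality, average in $h$, and apply (b).
\end{proof}

\section{Improvement through truncation}\label{sec:improve}

In this section, we show that $\partial_1u$ is close to $1$ only on a small set.

\begin{proposition}\label{small}
Assume \eqref{norm1} and \eqref{norm2}, with $K\geq K_0$. Then
\[
\left[\{\partial_1u>k+\tfrac\Delta2\}\cap B_{1/2}\right]\lesssim y.
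\]
\end{proposition}

\subsection{The case \texorpdfstring{$p\leq2$}{p at most 2}}
Here $|\nabla w|^2\lesssim d$ everywhere, by \eqref{lower}. Let $t$ be a median of $w$ in $B_1$. Each of the functions $\psi_\pm:=\min\{(w-t)_\pm,T\}$ vanishes on at least half of $B_1$. Poincar\'e's inequality and the flux bound therefore give $\|\psi_\pm\|^2_{W^{1,2}(B_1)}\lesssim\ve T$. By Lemma \ref{sphere}(a) and \eqref{numbers},
\[
[\{|w-t|\geq T\}]\lesssim\ve/T\leq y.
\]
On $\{\partial_1u>k+\frac\Delta2\}$ we have $|\nabla w|\geq\frac\Delta2$. Hence
\[
|\{\partial_1u>k+\tfrac\Delta2\}\cap\{|w-t|<T\}|\lesssim\ve T/\Delta^2\leq y^\kappa.
\]
Adding the two contributions proves Proposition \ref{small} for $p\leq2$.

\subsection{The case \texorpdfstring{$p>2$}{p larger than 2}}
Now $w$ may oscillate by much more than $T$ where both gradients are small. We first restrict $w$ to an interval of length comparable to $T$, and then enlarge the interval step by step.

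For an interval $I=[t_1,t_2]$, put $u_I:=v+\pi_I(w)$. Almost everywhere, $\nabla u_I=\nabla u$ on $\{t_1<w<t_2\}$ and $\nabla u_I=\nabla v$ elsewhere. In particular, $|\nabla u_I|\leq1$.

\begin{lemma}\label{trunc}
The function $g=u_I$ satisfies \eqref{approx} with $a=2\ve$.
\end{lemma}

\begin{proof}
Let $\chi$ be a piecewise affine function with compact support and $\int|\chi'|=2$. Testing the difference of the equations for $u$ and $v$ with $\chi(w)\varphi$, and using the flux bound, we get
\[
\left|\int\chi(w)\big(DF(\nabla u)-DF(\nabla v)\big)\cdot\nabla\varphi\,dx\right|=\left|\int\varphi\,\chi'(w)\,d\,dx\right|\leq2\ve\|\varphi\|_{L^\infty}.
\]
Let $\chi$ increase to $\one_{(t_1,t_2)}$, and add the equation for $v$.
\end{proof}

Next we estimate the set of points from which $w$ crosses a whole interval along a short segment. For $t\in\RR$ and $\delta>0$, let
\[
J(t,\delta):=\left\{x\in B_{7/8}:\ w(x)\leq t,\text{ and for some }h\leq h_0,\ W_h[u](x)>0\text{ and }w(x+he_1)\geq t+\delta\right\}.
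\]

\begin{lemma}\label{jump}
If $\delta\geq6T$, then $[J(t,\delta)]\lesssim y$.
\end{lemma}

\begin{proof}
Let $x\in J(t,\delta)$, with $h$ as in the definition. Since $W_h[u](x)>0$,
\[
\int_0^h\big(1-\partial_1u(x+se_1)\big)\,ds\leq\Delta h\leq T.
\]
The integrand is nonnegative. Hence the set of $s\in(0,h)$ with $\partial_1u(x+se_1)<\frac14$ has length at most $\frac43T$, and the variation of $w$ over it is at most $3T\leq\frac\delta2$. On the rest of the segment, $|\partial_1w|^2\lesssim d$ by \eqref{lower}. As $w$ crosses $[t,t+\delta]$, the Cauchy--Schwarz inequality gives
\[
\delta^2\lesssim h_0\int_0^{h_0}\big(d\,\one_{\{t<w<t+\delta\}}\big)(x+se_1)\,ds.
\]
Integrating in $x$ and using \eqref{numbers}, we find $|J(t,\delta)|\lesssim\ve h_0^2/\delta\leq y^\kappa$.
\end{proof}

For $l>0$ and $r\leq\frac78$, define
\[
S(I,l,r):=\{x\in B_r:W[u](x)>l,\ w(x)\in I\},\qquad Y(\delta,l,r):=\sup_{|I|=\delta}[S(I,l,r)].
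\]
By subadditivity, $Y(n\delta,l,r)\leq nY(\delta,l,r)$ for every positive integer $n$.

Let $I=[t,t+\delta]$ and $I^+=[t,t+2\delta]$. We claim that
\begin{align}
S(I,l,r)&\subset\big(\{W[u_{I^+}]>l\}\cap B_r\big)\cup J(t+\delta,\delta),\label{incl1}\\
\{W[u_{I^+}]>l\}\cap B_r&\subset S([t-\delta,t+2\delta],l,r)\cup J(t-\delta,\delta).\label{incl2}
\end{align}
Both inclusions use $W_h[v]\leq0$.

For \eqref{incl1}, suppose that $w(x)\in I$ and $W_h[u](x)>l$. Then $w(x+he_1)>w(x)$. If $w(x+he_1)\in I^+$, then $W_h[u_{I^+}](x)=W_h[u](x)$. Otherwise, $x\in J(t+\delta,\delta)$.

For \eqref{incl2}, suppose that $W_h[u_{I^+}](x)>l$. Then $\pi_{I^+}(w(x+he_1))>\pi_{I^+}(w(x))$, so $w(x)<t+2\delta$ and $w(x+he_1)>t$. Since $\pi_{I^+}$ is nondecreasing and $1$-Lipschitz, we also get $W_h[u](x)\geq W_h[u_{I^+}](x)>l$. The two alternatives in \eqref{incl2} correspond to $w(x)\geq t-\delta$ and $w(x)<t-\delta$.

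\begin{lemma}\label{recursion}
We have $Y(6T,\frac T{16},\frac78)\lesssim y$. Moreover, if $\delta\geq6T$, $0<l<T$, $\tau>0$ and $\frac34\leq r-\tau<r\leq\frac78$, then
\begin{equation}\label{rec}
Y(\delta,l+\tau T,r-\tau)\lesssim\tau^{-4-\kappa}\left(K\,Y(\delta,l,r)^\kappa+y\min\left\{1,\frac{KT}\delta\right\}\right).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the initial estimate.} Let $|I|=6T$. Since $\partial_1v\leq k$, \eqref{lower} gives $(\partial_1u_{I^+}-k)_+^2\lesssim d\,\one_{\{w\in I^+\}}$. Also, $W[u_{I^+}](x)\leq\int_0^{h_0}(\partial_1u_{I^+}-k)_+(x+se_1)\,ds$. Therefore
\[
\int_{B_{7/8}}W[u_{I^+}]^2\,dx\lesssim h_0^2\,\ve T,\qquad\text{so that}\qquad|\{W[u_{I^+}]>\tfrac T{16}\}\cap B_{7/8}|\lesssim\frac{\ve h_0^2}T\leq y^\kappa.
\]
The first claim follows from \eqref{incl1} and Lemma \ref{jump}.

\emph{Step 2: the case $\delta\leq KT$.} Let $|I|=\delta$, and let $\Phi$ correspond to $g=u_{I^+}$ and the level $l$. Let $\eta$ be the cut-off between $B_{r-\tau}$ and $B_r$ that Lemma \ref{sphere}(b) provides for the function $\one_{\{W[u_{I^+}]>l\}}$. By Lemmas \ref{cacc2}(c) and \ref{trunc}, followed by \eqref{incl2} and Lemma \ref{jump},
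\[
\int|\nabla(\eta\Phi)|^2\,dx\lesssim\ve T+KT^2\tau^{-1-\kappa}\big(Y(\delta,l,r)+y\big)^\kappa.
\]
Lemmas \ref{cacc2}(a) and \ref{sphere}(a), together with \eqref{numbers}, now give
\[
[\{W[u_{I^+}]>l+\tau T\}\cap B_{r-\tau}]\lesssim\tau^{-4-\kappa}\big(K\,Y(\delta,l,r)^\kappa+y\big).
\]
We obtain \eqref{rec} from \eqref{incl1} and Lemma \ref{jump}.

\emph{Step 3: the case $\delta>KT$.} Let $|I|=\delta$, and let $\Phi$ and $\cE$ correspond to $g=u$ and the level $l$, so that $a=0$. Put $\zeta:=\exp(-\dist(w,I)/\delta)$, so that $|\nabla\zeta|\leq\zeta|\nabla w|/\delta$. Summing over the translates $I+i\delta$, $i\in\mathbb Z$, we get
\[
\int_{B_1}\zeta^2d\,dx\lesssim\ve\delta,\qquad\big[\zeta^2\one_{\{W[u]>l\}\cap B_r}\big]\lesssim Y(\delta,l,r).
\]
Let $\eta$ be the cut-off between $B_{r-\tau}$ and $B_r$ that Lemma \ref{sphere}(b) provides for $\zeta^2\one_{\{W[u]>l\}}$. We have
\[
\Phi^2|\nabla w|^2\lesssim T^2(d+\cE).
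\]
Indeed, this follows from \eqref{lower} where $|\nabla u|\geq\frac18$, and from Lemma \ref{cacc2}(b) elsewhere. Lemma \ref{cacc2}(c), with the cut-off $\eta\zeta$, therefore gives
\[
\int\eta^2\zeta^2\cE\,dx+\int|\nabla(\eta\zeta\Phi)|^2\,dx\lesssim KT^2\tau^{-1-\kappa}Y(\delta,l,r)^\kappa+\frac{KT^2}{\delta^2}\left(\ve\delta+\int\eta^2\zeta^2\cE\,dx\right).
\]
Since $KT^2/\delta^2\leq1/K_0$, the last integral can be absorbed. On $S(I,l+\tau T,r-\tau)$ we have $\eta\zeta=1$, so Lemmas \ref{cacc2}(a) and \ref{sphere}(a) yield
\[
[S(I,l+\tau T,r-\tau)]\lesssim\tau^{-4-\kappa}\left(K\,Y(\delta,l,r)^\kappa+\frac{K\ve}\delta\right).
\]
This is \eqref{rec}, because $\ve\leq yT$.
\end{proof}

\begin{lemma}\label{Wbound}
If $K\geq K_0$, then $W[u]\leq T/8$ in $B_{3/4}$.
\end{lemma}

\begin{proof}
Fix an integer $Q\geq2$ with $Q^\omega\geq b^{1+\alpha}$, and set
\[
\delta_j:=6TQ^j,\qquad l_j:=\left(\tfrac18-2^{-j-4}\right)T,\qquad r_j:=\tfrac{13}{16}+2^{-j-4},\qquad X_j:=K^\alpha Y(\delta_j,l_j,r_j).
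\]
We apply \eqref{rec} with $\delta=\delta_{j+1}$, $l=l_j$, $r=r_j$ and $\tau=2^{-j-5}$. Note that $Y(\delta_{j+1},l_j,r_j)\leq QY(\delta_j,l_j,r_j)$ and
\[
y\min\{1,KT/\delta_{j+1}\}\leq y\,(KQ^{-j})^\omega\leq K^{-\alpha-\omega}b^{-(1+\alpha)j}.
\]
Since $1-\alpha\kappa=-\alpha$, we obtain
\[
X_0\lesssim K^{-2\omega},\qquad X_{j+1}\lesssim b^j\left(X_j^\kappa+K^{-\omega}b^{-(1+\alpha)j}\right).
\]
For $K_0$ large, Lemma \ref{iter} shows that $X_j\to0$.

For large $j$, a single interval of length $\delta_j$ contains the range of $w$. Hence $[\{W[u]>T/8\}\cap B_{13/16}]=0$. By continuity, $W[u]\leq T/8$ in the annulus $\{\frac14<|x|<\frac{13}{16}\}$. Now apply Lemma \ref{cacc2}(c) with $g=u$, $l=T/8$ and a cut-off between $B_{3/4}$ and $B_{13/16}$. The right-hand side vanishes, so $\Phi=0$ in $B_{3/4}$. The claim follows from Lemma \ref{cacc2}(a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{small} for $p>2$]
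Let $\psi:=(\partial_1u-k-\frac\Delta8)_+\leq\Delta$. By Lemma \ref{Wbound}, for $x\in B_{3/4}$ the mean of $\partial_1u$ over the segment $[x,x+h_0e_1]$ is at most $k+\frac\Delta8$. So $\psi$ vanishes somewhere on this segment, and
\[
\psi(x)^2\leq h_0\int_0^{h_0}|\partial_1\psi(x+se_1)|^2\,ds\qquad\text{for a.e. }x\in B_{3/4}.
\]
Fix an integer $n$ with $2\gamma n\geq\alpha+1+2\gamma$. Take $K_0$ so large that $h_0\leq\frac1{8n}$, and put $\rho_i:=\frac34-\frac i{4n}$. For $0\leq i<n$, Lemma \ref{cacc1} gives
\[
\int_{B_{\rho_{i+1}}}\psi^2\,dx\leq h_0^2\int_{B_{\rho_{i+1}+h_0}}|\nabla\psi|^2\,dx\lesssim Kh_0^2\int_{B_{\rho_i}}\psi^2\,dx=K^{-2\gamma}\int_{B_{\rho_i}}\psi^2\,dx.
\]
After $n$ steps, $\int_{B_{1/2}}\psi^2\,dx\lesssim K^{-2\gamma n}\Delta^2\leq y^\kappa\Delta^2$. Thus $|\{\partial_1u>k+\frac\Delta2\}\cap B_{1/2}|\lesssim y^\kappa$, which implies the proposition.
\end{proof}

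\section{De Giorgi Iteration}\label{sec:dg}

\begin{proposition}\label{key}
There is $K_0=K_0(N,p,m,\beta)$ such that \eqref{norm1} and \eqref{norm2}, with $K\geq K_0$, imply $|\nabla u(0)|\leq1-\frac\Delta4$.
\end{proposition}

\begin{proof}
The hypotheses are invariant under rotations, so it suffices to bound $\partial_1u(0)$. Set
\[
l_j:=k+\left(\tfrac34-2^{-j-2}\right)\Delta,\qquad r_j:=\tfrac38+2^{-j-3},\qquad X_j:=K^\alpha[\{\partial_1u>l_j\}\cap B_{r_j}].
\]
Proposition \ref{small} gives $X_0\lesssim K^{-2\omega}$. Let $\psi_j:=(\partial_1u-l_j)_+\leq\Delta$, and let $\eta_j$ be the cut-off between $B_{r_{j+1}}$ and $B_{r_j}$ that Lemma \ref{sphere}(b) provides for $\one_{\{\partial_1u>l_j\}}$. By Lemma \ref{cacc1},
\[
\int|\nabla(\eta_j\psi_j)|^2\,dx\lesssim2^{(1+\kappa)j}K\Delta^2(K^{-\alpha}X_j)^\kappa.
\]
On $\{\partial_1u>l_{j+1}\}\cap B_{r_{j+1}}$ we have $\eta_j\psi_j\geq2^{-j-3}\Delta$. Lemma \ref{sphere}(a) then gives $X_{j+1}\lesssim b^jX_j^\kappa$.

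For $K_0$ large, Lemma \ref{iter} shows that $X_j\to0$. Hence $\partial_1u\leq k+\frac34\Delta=1-\frac\Delta4$ in $\{\frac14<|x|<\frac38\}$. Lemma \ref{cacc1}, with a cut-off whose gradient is supported in this annulus, extends the bound to $B_{1/4}$.
\end{proof}

\section{Potential estimates}\label{sec:pot}

From now on, $F$ satisfies \eqref{hyp}, and $\beta,\theta$ are as in \eqref{restriction}.

\subsection{Stability of the Lipschitz constant}
In the next estimate it is essential that the coefficient of $k^\theta$ is exactly one.

\begin{proposition}\label{stability}
Let $u,v\in C^1(\overline{B_R})$ be solutions in $B_R$, and suppose that $|\nabla v|\leq k$ in $B_R$ for some $k\geq1$. Then
\[
\sup_{B_{R/2}}|\nabla u|^\theta\leq k^\theta+C\,\frac{\Fl(u,v;B_R)}{R^{N-1}},\qquad C=C(N,p,q,m,M,\beta).
\]
\end{proposition}

\begin{proof}
Let $G:=(|\nabla u|^\theta-k^\theta)_+$, and let $x_0$ maximize $(R-|x|)^{N-1}G(x)$ on $\overline{B_R}$. We may assume that the maximum is positive. Write $G_0:=G(x_0)$ and $c_\theta:=\max\{\theta,1/\theta\}$, so that
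\begin{equation}\label{ctheta}
c_\theta^{-1}(1-t^\theta)\leq1-t\leq c_\theta(1-t^\theta)\qquad\text{for }0\leq t\leq1.
\end{equation}
Put $\tau':=(16c_\theta^2)^{-1}$, and define $\tau\in(0,1)$ by $(1-\tau)^{1-N}=1+\tau'$. Let
\[
\rho:=\tau(R-|x_0|),\qquad L^\theta:=k^\theta+(1+\tau')G_0,\qquad\Delta:=\min\left\{1-\frac kL,\frac12\right\}.
\]
By the choice of $x_0$, we have $|\nabla u|\leq L$ in $B_\rho(x_0)$. By \eqref{ctheta},
\begin{equation}\label{pick}
\Delta\geq\frac{G_0}{2c_\theta L^\theta}\qquad\text{and}\qquad1-\frac{|\nabla u(x_0)|}L\leq\frac{c_\theta\tau'G_0}{L^\theta}\leq\frac\Delta8.
\end{equation}

Consider the rescaled functions
\[
\tilde u(x):=\frac{u(x_0+\rho x)}{L\rho},\qquad\tilde v(x):=\frac{v(x_0+\rho x)}{L\rho},\qquad\tilde F(z):=\frac{F(Lz)}{L^p}.
\]
Since $L\geq1$, the integrand $\tilde F$ satisfies \eqref{norm1} with $\lambda/L$ in place of $\lambda$ and with $K=K_1L^{q-p}$. Here $K_1\geq K_0$ depends only on the data. Moreover, $|\nabla\tilde u|\leq1$ and $|\nabla\tilde v|\leq1-\Delta$ in $B_1$, and the flux relative to $\tilde F$ satisfies
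\[
\Fl(\tilde u,\tilde v;B_1)\leq\rho^{1-N}L^{1-p}\Fl(u,v;B_R).
\]
By \eqref{pick}, the conclusion of Proposition \ref{key} fails for $\tilde u$. Hence $\Fl(\tilde u,\tilde v;B_1)>K^{-\beta}\Delta$, and so
\[
\Fl(u,v;B_R)\geq K_1^{-\beta}\rho^{N-1}L^{\theta}\Delta\gtrsim(R-|x_0|)^{N-1}G_0\geq\left(\frac R2\right)^{N-1}\sup_{B_{R/2}}G.\qedhere
\]
\end{proof}

\subsection{The homogeneous equation}

\begin{lemma}\label{homog}
If $v\in W^{1,q}(B_R)$ is a solution in $B_R$, then
\[
\sup_{B_{R/8}}|\nabla v|^\theta\lesssim\left(1+\fint_{B_R}|\nabla v|^p\,dx\right)^{\frac{q-1}p}.
\]
\end{lemma}

\begin{proof}
By scaling we may take $R=1$, and we may assume that $v$ has mean zero. Put $P:=1+\|\nabla v\|_{L^p(B_1)}$ and $A:=DF(\nabla v)$.

If $p<N-1$, then \eqref{restriction} gives $(q-p)(N-1-p)\leq2\beta(q-p)<2(p-1)\leq p^2$, that is, $\frac1p-\frac1q\leq\frac1{N-1}$. So in all cases $W^{1,p}$ embeds into $L^q$ on spheres. Consequently, there is a set $G\subset(\frac12,1)$ with $|G|\geq\frac14$ such that $\|v\|_{L^q(\partial B_\rho)}\lesssim P$ for $\rho\in G$.

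Let $\eta(x):=|G\cap(|x|,1)|/|G|$, and test the equation with $\eta^qv$. By \eqref{dual},
\[
\int\eta^q|A|^{q'}\,dx\lesssim1+\int\eta^{q-1}|A||v||\nabla\eta|\,dx\lesssim1+P\left(\int\eta^q|A|^{q'}\,dx\right)^{1/q'}.
\]
Therefore $\int_{B_{1/2}}|A|\,dx\lesssim P^{q-1}$.

Now test with $\eta_1(\pi_I(v)-\min I)$, where $\eta_1$ is a standard cut-off between $B_{1/4}$ and $B_{1/2}$. This gives $\Fl(v,0;B_{1/4})\lesssim P^{q-1}$. It remains to apply Proposition \ref{stability} in $B_{1/4}$ to the solutions $v$ and $0$, with $k=1$.
\end{proof}

\subsection{The estimate for regular problems}

\begin{proposition}\label{apriori}
Let $F,B,g,f,u$ be as in Theorem \ref{lieb}. Then, for every $x\in\frac12B$,
\[
|\nabla u(x)|^\theta\lesssim\II^f(x,B)+\left(1+\fint_BF(\nabla g)\,dy\right)^{\frac{q-1}p}.
\]
The implicit constant does not depend on $c_F$ or on $\|f\|_{L^\infty}$.
\end{proposition}

\begin{proof}
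Let $R$ be the radius of $B$. Put $B^{-1}:=B$, and $B^j:=B_{r_j}(x)$ with $r_j:=2^{-j-4}R$ for $j\geq0$. For $j\geq-1$, let $u_j$ be the minimizer in $B$ with boundary datum $g$ and right-hand side $f\one_{B\setminus B^j}$. Thus $u_j$ is a solution in $B^j$. Set
\[
k_j:=\max\Big\{1,\sup_{B^{j+1}}|\nabla u_j|\Big\}.
\]
By minimality, $\int_BF(\nabla u_{-1})\leq\int_BF(\nabla g)$. So Lemma \ref{homog} in $B_{R/2}(x)$, together with \eqref{basic}, gives
\[
k_{-1}^\theta\lesssim\left(1+\fint_BF(\nabla g)\,dy\right)^{\frac{q-1}p}.
\]

For $j\geq0$, both $u_j$ and $u_{j-1}$ are solutions in $B^j$ and belong to $C^1(\overline{B^j})$. Moreover, $|\nabla u_{j-1}|\leq k_{j-1}$ in $B^j$. By Proposition \ref{stability} and Lemma \ref{fluxlemma},
\[
k_j^\theta\leq k_{j-1}^\theta+\frac C{r_j^{N-1}}\int_{B^{j-1}\setminus B^j}|f|\,dy\leq k_{j-1}^\theta+C\,\II^f(x,B^{j-1}\setminus B^j).
\]
Summing, we obtain $|\nabla u_j(x)|^\theta\leq k_{-1}^\theta+C\,\II^f(x,B)$ for all $j$.

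Finally, by Theorem \ref{lieb}, the sequence $u_j$ is bounded in $L^\infty(B)$ and in $C^{1,\sigma}_{\loc}(B)$. In addition,
\[
\int_B\cD(\nabla u,\nabla u_j)\,dy=\int_{B^j}f\,(u-u_j)\,dy\to0.
\]
Hence $\nabla u_j\to\nabla u$ locally uniformly in $B$, and the estimate follows.
\end{proof}

\section{Passage to limit in the regularization process}\label{sec:limit}

\begin{proof}[Proof of Theorem \ref{maintheorem}]
We use the approximations of Section \ref{scheme}. Since $|\cdot|^{1-N}*\varrho_n\lesssim|\cdot|^{1-N}$, we have $\II^{f_n}(x,B)\lesssim\II^\mu(x,2B)$. Proposition \ref{apriori} therefore gives
\begin{equation}\label{estn}
|\nabla u^{(n)}(x)|^\theta\lesssim\II^\mu(x,2B)+\left(1+\fint_BF_n(\nabla U_n)\,dy\right)^{\frac{q-1}p}\qquad\text{for }x\in\tfrac12B.
\end{equation}
By the minimality of $u^{(n)}$,
\begin{equation}\label{minn}
\int_BF(\nabla u^{(n)})\,dx\leq\int_BF_n(\nabla U_n)\,dx+\langle f_n,u^{(n)}-U_n\rangle.
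\end{equation}
We have $f_n\to\mu$ in $W^{-1,p'}(B)$ and $U_n\to U$ in $W^{1,p}(B)$. Hence \eqref{basic}, \eqref{jensen} and \eqref{minn} show that $u^{(n)}$ is bounded in $W^{1,p}(B)$. Along a subsequence, $u^{(n)}\rightharpoonup\bar u\in U+W_0^{1,p}(B)$. By lower semicontinuity,
\[
\int_BF(\nabla\bar u)\,dx-\langle\mu,\bar u-U\rangle\leq\int_BF(\nabla U)\,dx.
\]
Since $F$ is strictly convex, \eqref{mainprob} forces $\bar u=U$.

A pointwise bound on the modulus of a vector field defines a closed convex subset of $L^p$, so it is preserved under weak convergence. Thus \eqref{estn} and \eqref{jensen} yield \eqref{mainest}.
\end{proof}

Corollary \ref{cor} follows by taking $\beta$ close to $\frac12\max\{N-2,1\}$.

\section{Sharpness of the estimates}\label{sec:sharp}

We now prove Theorem \ref{sharp}. The integrand is stiff in the direction $e_N$ along the $z_1$-axis. A source placed far away along the $x_N$-axis then changes the gradient at the origin by much more than its Riesz potential there. We accumulate this effect over many widely separated scales.

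\subsection{The integrand}
For $|z|\geq1$, put $\delta(z):=|z|^{2-q}$ and $\Psi(z):=(z_N^2+\delta(z)^2)^{1/2}$. A direct computation gives
\[
D^2\Psi\,\xi\cdot\xi=\frac{(\delta\,\xi_N-z_N\,D\delta\cdot\xi)^2}{\Psi^3}+\frac\delta\Psi\,D^2\delta\,\xi\cdot\xi.
\]
We have $|D\delta|\leq C$ and $|D^2\delta|\leq C|z|^{-q}\leq C|z|^{p-2}$. So the first term lies between $0$ and $C|z|^{q-2}|\xi|^2$, and the second is at most $C|z|^{p-2}|\xi|^2$ in absolute value.

Let $\chi_0$ be a smooth function with $\chi_0=0$ in $B_1$ and $\chi_0=1$ outside $B_{3/2}$. For $C_1$ large, the integrand
\[
F(z):=C_1(|z|_\lambda^p-\lambda^p)+\chi_0(z)\Psi(z)
\]
satisfies \eqref{hyp}, and it is smooth away from the origin. For $t\geq2$, the matrix $D^2F(te_1)$ is diagonal, with entries
\[
a_i(t)\approx t^{p-2}\quad(i<N),\qquad a_N(t)\approx t^{q-2}.
\]

\subsection{The building block}
Write $x=(x',x_N)$, and let $\Delta'$ be the Laplacian in $x'$. Take $\phi_0\in C_c^\infty(\RR^{N-1})$ equal to $x_1$ near the origin, and $\chi_1\in C_c^\infty(-1,1)$ equal to $1$ near the origin. Define
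\[
\phi(x):=\chi_1(x_N)\sum_{i=0}^N\frac{x_N^{2i}}{(2i)!}(-\Delta')^i\phi_0(x').
\]
Then $\phi\in C_c^\infty(\RR^N)$, and $\phi=x_1$ near the origin. The Laplacian of the sum telescopes, so the Laplacian of $\phi$ is bounded by $C|x_N|^{2N}$, and hence by $C|x_N|^{N-1}$.

For $t\geq2$, let $\phi_t$ be obtained from $\phi$ by replacing each $x_i$ with $\sqrt{a_1(t)/a_i(t)}\,x_i$, and put $\ell:=\sqrt{a_N(t)/a_1(t)}\approx t^{(q-p)/2}$. We still have $\phi_t=x_1$ near the origin. The function $g_t:=-\sum_ia_i(t)\partial_i^2\phi_t$ is supported in $\{|x'|\leq C,\ |x_N|\leq\ell\}$, and $|g_t|\leq Ct^{p-2}(|x_N|/\ell)^{N-1}$. Therefore
\[
\II^{g_t}(0)\leq Ct^{p-2}\ell^{2-N}\leq Ct^{\theta_*-1}.
\]

Now set
\[
f_{t,\ve}:=-\dv DF(te_1+\ve\nabla\phi_t).
\]
This function is supported in the support of $\phi_t$, and $f_{t,\ve}=\ve g_t+O(\ve^2)$ as $\ve\to0$, uniformly in $x$ and locally uniformly in $t$. Hence, for every bounded range of $t$, there is $\ve\in(0,1]$ such that
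\begin{equation}\label{block}
\ve\|\nabla\phi_t\|_{L^\infty}\leq1,\qquad\sup_{\RR^N}\II^{f_{t,\ve}}\leq1,\qquad\II^{f_{t,\ve}}(0)\leq C\ve t^{\theta_*-1},
\end{equation}
with $C$ independent of $t$ and $\ve$.

\subsection{Proof of Theorem \ref{sharp}}
Let $t_0:=2$ and $t_{j+1}:=t_j+\ve_j$, where $\ve_j$ satisfies \eqref{block} for $t=t_j$. Since $\ve$ can be kept fixed on bounded ranges of $t$, we can arrange that $t_j\to\infty$. Note that $t_j\leq j+2$. The potentials $P_j:=\II^{f_{t_j,\ve_j}}$ are continuous and vanish at infinity.

For scales $\rho_j>0$ to be chosen, define
\[
U_J(x):=2x_1+\sum_{j<J}\ve_j\rho_j\,\phi_{t_j}\!\left(\frac x{\rho_j}\right),\qquad f_j(x):=\frac1{\rho_j}f_{t_j,\ve_j}\!\left(\frac x{\rho_j}\right).
\]
By scaling, $\II^{f_j}(x)=P_j(x/\rho_j)$. We choose radii $R_j\leq2^{-j}$ and the scales $\rho_j$ inductively, as follows.
\begin{enumerate}[label=(\roman*)]
\item First choose $R_j$, smaller than the previous radii, so that in $B_{R_j}$ we have $U_j=t_jx_1$ and $\II^{f_i}\leq P_i(0)+2^{-i}$ for all $i<j$.
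\item Then choose $\rho_j$ so small that $\phi_{t_j}(\cdot/\rho_j)$ is supported in $B_{R_j}$ and $\II^{f_j}\leq2^{-j}$ outside $B_{R_j}$.
\end{enumerate}
Each $U_J$ is smooth and solves $-\dv DF(\nabla U_J)=\sum_{j<J}f_j$. By convexity, it is a local minimizer. We have $|\nabla U_J|\leq j+3$ outside $B_{R_{j+1}}$, so $U_J$ is bounded in $W^{1,s}_{\loc}$ for every $s<\infty$, uniformly in $J$.

Every point $x\neq0$ lies either outside $B_{R_0}$ or in exactly one shell $B_{R_i}\setminus B_{R_{i+1}}$. In that shell, we use (i) for the indices $j<i$, the second bound in \eqref{block} for $j=i$, and (ii) for $j>i$. Outside $B_{R_0}$ we use only (ii). This gives
\begin{equation}\label{potsum}
\sup_{\RR^N}\sum_{j<J}\II^{f_j}\leq C+C\sum_{j<J}\ve_jt_j^{\theta_*-1}\leq C+C\int_2^{t_J}t^{\theta_*-1}\,dt.
\end{equation}

(a) If $\theta>\max\{\theta_*,0\}$, then the right-hand side of \eqref{potsum} is $o(t_J^\theta)$. The energies $\int_{B_1}F(\nabla U_J)\,dx$ are bounded, while $|\nabla U_J|=t_J$ in $B_{R_J}$. So \eqref{mainest} cannot hold with a constant independent of $J$.

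(b) Here $\theta_*<0$, so \eqref{potsum} is bounded independently of $J$. Hence $f:=\sum_jf_j$ converges in $L^1$, is supported in $\overline{B_1}$, and has bounded Riesz potential. The functions $U_J$ converge in every $W^{1,s}_{\loc}$, $s<\infty$, to a function $U$ with $-\dv DF(\nabla U)=f$. Since $DF(\nabla U)\in L^{p'}_{\loc}$, we have $f\in W^{-1,p'}_{\loc}$, and $U$ is a local minimizer by convexity. Finally, $|\nabla U|\geq t_j-1$ in $B_{R_j}\setminus B_{R_{j+1}}$, so $U$ is not Lipschitz near the origin. \qed

\end{document}
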